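\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,mathrsfs,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathscr{A}}
\newcommand{\K}{\mathscr{K}}
\newcommand{\X}{\mathfrak{X}}
\newcommand{\Y}{\mathfrak{Y}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\e}{\varepsilon}
\newcommand{\pf}{\noindent{\bf Proof.} }
\newcommand{\ep}{\hfill$\Box$\medskip}

\begin{document}
\title{\Large\bf Minimal Type-I Blowup for the Navier-Stokes Equation\\ with Compactly Supported Data}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the incompressible Navier-Stokes equations in $\R^d$, $d\ge3$, let $M_p$ be the infimum of
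$$\limsup_{t\to T}\,(T-t)^{(1-d/p)/2}\|u(t)\|_p$$
over all solutions that blow up at a finite time $T$. For $d=3$ and $3<p<\infty$, Li, Ozawa and Wang showed that a finite $M_p$ is attained by a solution bounded in $\dot B^{-1+6/p}_{p/2,\infty}$. We prove that for all $d\ge3$ and $d<p<\infty$, a finite $M_p$ is attained by smooth compactly supported data, and also by smooth periodic data. The solution with compactly supported data satisfies $|u|\lesssim(|x|+\sqrt{T-t})^{-1}$ and is bounded in $\dot B^{-1+d/q}_{q,\infty}$ for every $1\le q\le\infty$. Consequently, any nonzero ancient solution with the type-I rate in some $L^p$, $p<\infty$, gives rise to unforced blowup from smooth compactly supported data. No self-similarity is assumed. We also obtain a minimal solution for $p=\infty$. Whether $M_p$ is finite remains open.
\end{abstract}

\section{Introduction}

We consider real-valued solutions of the Navier-Stokes equations (NS) in $\R^d$, $d\ge3$:
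\begin{equation}\label{NS}
u_t-\Delta u+u\cdot\nabla u+\nabla\pi=0,\quad \dv u=0,\quad u(x,0)=u_0(x).
\end{equation}
With the Leray projection $\mathbb P$, their integral form is
\begin{equation}\label{NSI}
u(t)=e^{(t-s)\Delta}u(s)-\A_s(u\otimes u)(t),\qquad
\A_sF(t):=\int_s^te^{(t-\tau)\Delta}\mathbb P\dv F(\tau)\,d\tau .
\end{equation}
A \emph{solution} on a time interval is a divergence-free field which is bounded and continuous on compact subintervals and satisfies \eqref{NSI} for all $s<t$. It \emph{blows up} at the right endpoint $T$ if it is unbounded as $t\to T$. It is \emph{ancient} if the interval is $(-\infty,0)$. A \emph{forced} solution has the additional term $\int_s^te^{(t-\tau)\Delta}f\,d\tau$ in \eqref{NSI}, with $f$ bounded and divergence free. The equation is invariant under the scaling $S_\lambda u(x,t)=\lambda u(\lambda x,\lambda^2t)$.

Let $L^p_\sigma$ be the space of divergence-free fields in $L^p$. For $u_0\in L^p_\sigma$, $d<p\le\infty$, we denote the maximal mild solution by $NS(u_0)$ and its lifespan by $T(u_0)$ (see \cite{Gi86,GIM}). Put
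$$\gamma_p=\frac12\Big(1-\frac dp\Big),\qquad
\ell_p(u)=\limsup_{t\to T}\,(T-t)^{\gamma_p}\|u(t)\|_p,\qquad
[U]_p=\sup_{t<0}\,(-t)^{\gamma_p}\|U(t)\|_p ,$$
where $T$ is the right endpoint of the time interval and $U$ is ancient. By Leray \cite{Le34} and Giga \cite{Gi86}, $\ell_p(u)\ge c>0$ for every blowup solution. The blowup is of \emph{type I in $L^p$} if $\ell_p(u)<\infty$.

Type-I blowup has been excluded in special cases. These include self-similar solutions \cite{NRS,Ts98}, axisymmetric solutions in $\R^3$ \cite{KNSS}, and rotated or discretely self-similar solutions in certain ranges of the parameters \cite{CW,PV}. The general case is open. Blowup with a smooth force was recently constructed in \cite{OA}; see also \cite{LR}, where the velocity grows faster than the type-I rate.

Rescaling near a singularity produces ancient solutions \cite{KNSS}. In the opposite direction, Albritton and Barker \cite{AB} showed in $\R^3$ that a nonzero ancient solution with type-I bounds yields a singular suitable weak solution in a parabolic cylinder. Their argument does not produce finite-energy data for the unforced Cauchy problem.

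Following the work of Poulon \cite{Po15} in $\dot H^s$, Li, Ozawa and Wang studied the quantity
$$M_p:=\inf\{\ell_p(NS(u_0)):\ u_0\in L^p_\sigma,\ T(u_0)<\infty\},\qquad \inf\emptyset=\infty .$$
A blowup solution with $\ell_p=M_p<\infty$ will be called \emph{minimal}.

\begin{thm}[{\cite[Theorem 1.5]{LOW}}]\label{old}
Let $d=3$, $3<p<\infty$ and $M_p<\infty$. Some solution $\Phi$ blows up at time $1$, is bounded in $\dot B^{-1+6/p}_{p/2,\infty}$, and satisfies
$\sup_{0<t<1}(1-t)^{\gamma_p}\|\Phi(t)\|_p=\ell_p(\Phi)=M_p$.
\end{thm}

This solution is obtained as a limit of rescalings and need not have finite energy. Our main result is the following.

\begin{thm}\label{main}
Let $d\ge3$, $d<p<\infty$ and $M_p<\infty$.
\begin{itemize}
\item[\rm(i)] There is a divergence-free $\Phi_0\in C_c^\infty(\R^d)$ such that $\Phi=NS(\Phi_0)$ blows up at time $1$, $\ell_p(\Phi)=M_p$, and
\begin{equation}\label{bounds}
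|\Phi(x,t)|\le\frac{C}{|x|+\sqrt{1-t}},\qquad
\sup_t\|\Phi(t)\|_{\dot B^{-1+d/q}_{q,\infty}}<\infty\quad(1\le q\le\infty).
\end{equation}
For any given $\e>0$ one can also arrange that $\sup_t(1-t)^{\gamma_p}\|\Phi(t)\|_p\le M_p+\e$.
\item[\rm(ii)] There is an ancient solution $V$, blowing up at time $0$, such that $[V]_p=\ell_p(V)=M_p$ and $V(\cdot,t-1)$ satisfies \eqref{bounds} on $-\infty<t<1$.
\item[\rm(iii)] Among blowup solutions with smooth $\mathbb Z^d$-periodic data, the infimum of
$\limsup_{t\to T}(T-t)^{\gamma_p}\|u(t)\|_{L^p(\mathbb T^d)}$ equals $M_p$ and is attained.
\item[\rm(iv)] Every minimal solution $u=NS(u_0)$ has exactly one singular point $x_0$ at $T=T(u_0)$, and
$|u(x,t)|\lesssim1+(|x-x_0|+\sqrt{T-t})^{-1}$ for $T/2\le t<T$.
\end{itemize}
\end{thm}

Parts (i) and (iii) rest on a stability theorem of finite codimension, which does not require minimality.

\begin{thm}\label{local}
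Let $d<p<\infty$ and let $U\not\equiv0$ be an ancient solution with
\begin{equation}\label{decay}
|U(x,t)|\le C(|x|+\sqrt{-t})^{-1}.
\end{equation}
Then there are an ancient solution $V$, a number $\delta>0$ and a finite-dimensional space $E$ of divergence-free $C_c^\infty$ fields with the following properties. The solution $V$ is a locally uniform limit of $S_{\lambda_n}U$ with $\lambda_n\to\infty$, and it blows up at time $0$. Moreover, for every $\varphi\in L^p_\sigma$ sufficiently close to $V(-1)$:
\begin{itemize}
\item[\rm(i)] There is $\zeta\in E$ such that $T(\varphi+\zeta)=1$ and
$$\|NS(\varphi+\zeta)(t)-V(t-1)\|_p\le C\|\varphi-V(-1)\|_p\,(1-t)^{-\gamma_p+\delta}.$$
\item[\rm(ii)] Let $\varphi\in C_c^\infty$, let $L$ be large and put $Q=[-L/2,L/2)^d$. There is $\zeta\in E$ such that the solution $u$ with datum $\sum_{n\in\mathbb Z^d}(\varphi+\zeta)(\cdot+Ln)$ blows up at time $1$ and
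$\|u(t)-V(t-1)\|_{L^p(Q)}\lesssim(1-t)^{-\gamma_p+\delta}$.
\end{itemize}
\end{thm}

\begin{cor}\label{equiv}
For $d\ge3$ the following statements are equivalent.
\begin{itemize}
\item[\rm(a)] $M_p<\infty$ for some $p\in(d,\infty)$.
\item[\rm(b)] $M_p<\infty$ for all $p\in(d,\infty]$.
\item[\rm(c)] Some ancient solution $U\not\equiv0$ has $[U]_p<\infty$ for some $p\in(d,\infty)$.
\item[\rm(d)] Some datum in $C_c^\infty$ leads to blowup with $|u|\lesssim(|x|+\sqrt{T-t})^{-1}$.
\item[\rm(e)] Some smooth periodic datum leads to type-I blowup in $L^p(\mathbb T^d)$ for some $p\in(d,\infty)$.
\item[\rm(f)] Some solution with a force $\mathbb Pf$, $f\in C_c^\infty(\R^d\times\R)$, has type-I blowup in $L^p$ for some $p\in(d,\infty)$.
\end{itemize}
\end{cor}

The Besov bounds in \eqref{bounds} are not tied to minimality.

\begin{thm}\label{crit}
Let $d<p<\infty$. Suppose that $u$ is ancient with $[u]_p<\infty$, or that $u=NS(u_0)$ with $u_0\in L^p_\sigma\cap\dot B^{d-1}_{1,\infty}$, $T(u_0)<\infty$ and $\ell_p(u)<\infty$. Then $\ell_q(u)<\infty$ for all $d<q\le\infty$. Moreover, $u(t)$ stays bounded in $L^{d,\infty}$ and in $\dot B^{-1+d/q}_{q,\infty}$ for all $1\le q\le\infty$.
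\end{thm}

Finally, Theorem \ref{old} extends to the endpoint $p=\infty$.

\begin{thm}\label{end}
Every ancient solution with $[U]_\infty<\infty$ satisfies
\begin{equation}\label{morrey}
\sup_{t<0,\ y\in\R^d,\ r>0}\ r^{2-d}\int_{B(y,r)}|U(x,t)|^2dx<\infty ,
\end{equation}
and hence is bounded in $\dot B^{-1}_{\infty,\infty}$. If $M_\infty<\infty$, then one such solution blows up at time $0$ with $[U]_\infty=\ell_\infty(U)=M_\infty$.
\end{thm}

\begin{rem}\rm We add some comments on these results.
\begin{itemize}
\item[(i)] Theorem \ref{main}(ii) with $d=3$, $q=p/2$ contains Theorem \ref{old}. For $d=3$ and $q<\infty$, the last index of the Besov spaces in \eqref{bounds} cannot be made finite, by \cite{GKP}.
\item[(ii)] A nonzero backward discretely self-similar solution satisfying \eqref{decay} would lead to unforced blowup from smooth data, both in $\R^d$ and on $\mathbb T^d$. In this case $V$ in Theorem \ref{local} is a rescaling of $U$. In particular, global regularity in either setting implies Perelman's conjecture on rotated self-similar solutions, as stated in \cite{PV}.
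\item[(iii)] It is observed in \cite{AB} that the usual type-I conditions are not known to imply each other, and in \cite[Remark 3.2]{AB} that $[U]_\infty<\infty$ does not appear to control the local energy. Theorems \ref{crit} and \ref{end} supply some of these implications. For suitable weak solutions in $\R^3$, a local version of \eqref{morrey} is known; see \cite{SZ,AB}.
\item[(iv)] The use of a minimal element follows \cite{Po15,LOW}, and zooming out on an ancient solution is taken from \cite{AB}. For discretely self-similar solutions in $L^p(\R^3)$, the bound \eqref{decay} is due to Chae and Wolf \cite{CW}. Truncating a self-similar profile and correcting finitely many unstable modes is a familiar scheme; see \cite{SWZZ} for a recent instance. Here there is no profile to linearize about. We use instead an invariant measure of the scaling and Lyapunov exponents, in the manner of Ruelle \cite{Ru} and Ma\~n\'e \cite{Ma}.
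\item[(v)] Like Theorem \ref{old}, Theorem \ref{main} is conditional: we do not decide whether $M_p$ is finite. We also do not know whether $M_\infty<\infty$ implies the statements of Corollary \ref{equiv}, or whether $\e=0$ is possible in Theorem \ref{main}(i).
\end{itemize}
\end{rem}

\subsection{Besov spaces and basic estimates}

We write $A\lesssim B$ for $A\le CB$. Let $\triangle_j$ and $P_{\le N}$ be the usual Littlewood-Paley operators, and let
$$\B_q:=\dot B^{-1+d/q}_{q,\infty},\qquad \|g\|_{\B_q}=\sup_{j\in\mathbb Z}2^{j(d/q-1)}\|\triangle_jg\|_q .$$
The spaces $\B_q$ increase with $q$, and $C_c^\infty\subset\B_1\subset L^{d,\infty}$; see \cite{BCD}. The kernel $K$ of $e^{t\Delta}\mathbb P\dv$ satisfies
\begin{equation}\label{kernel}
|\partial_t^j\nabla^kK(x,t)|\lesssim(|x|+\sqrt t)^{-d-1-k-2j}.
\end{equation}
For $1\le r\le q\le\infty$ we have
\begin{align}
\|e^{t\Delta}\mathbb P\dv F\|_q&\lesssim t^{-\frac12-\frac d2(\frac1r-\frac1q)}\|F\|_r,\label{LrLq}\\
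\|\triangle_je^{t\Delta}\mathbb P\dv F\|_q&\lesssim2^je^{-c4^jt}\|\triangle_jF\|_q.\label{dyadic}
\end{align}
We often use the identity
\begin{equation}\label{beta}
\int_{-\infty}^t(t-s)^{-a}(-s)^{-b}ds=C(-t)^{1-a-b},\qquad t<0,\quad a<1<a+b.
\end{equation}
The local theory \cite{Gi86,GIM} gives constants $c_q>0$, $d<q\le\infty$, such that for a solution on $[s,T)$,
\begin{equation}\label{small}
(T-s)^{\gamma_q}\|u(s)\|_q\le c_q\ \Longrightarrow\
\sup_{s\le t<T}\|u(t)\|_q\le2\|u(s)\|_q\ \text{ and $u$ does not blow up at $T$}.
\end{equation}
For $q=\infty$ the same contraction argument applies to forced solutions, with $\|u(s)\|_\infty+(T-s)\|f\|_\infty$ in place of $\|u(s)\|_\infty$. Solutions are smooth in the interior of their time interval, and they are unique forward in time, also in the class $C_tL^p_x$, $d<p<\infty$. If $T(u_0)<\infty$, then $NS(u_0)$ blows up at $T(u_0)$.

The paper is arranged as follows. Section \ref{s2} constructs minimal ancient solutions and proves Theorem \ref{end}. Section \ref{s3} proves Theorem \ref{crit}. Section \ref{s4} describes the shape of minimal solutions, and Section \ref{s5} proves Theorem \ref{local}. Theorem \ref{main} and Corollary \ref{equiv} follow in Section \ref{s6}. The Appendix states the result from ergodic theory that we use.

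\section{Ancient solutions}\label{s2}

In this section $d<p\le\infty$.

\subsection{Compactness}

\begin{lem}\label{smooth}{\rm(Smoothing)}
Let $t<0$ and let $u$ be a solution on $[2t,t]$ with force $f$. If $\|u(s)\|_{L^p(B(y,\sqrt{-t}))}\le M(-t)^{-\gamma_p}$ for all $y\in\R^d$ and $s\in[2t,t]$, then
$$\|u(t)\|_\infty\le C(M)(-t)^{-1/2}+2(-t)\|f\|_\infty .$$
\end{lem}
\pf By scaling, let $t=-1$. Let $0<h\le1$. Covering $\R^d$ by cubes of side $\sqrt h$ and using \eqref{kernel}, we get
$$\|e^{h\Delta}g\|_\infty+h^{1/2}\|K(h)*g\|_\infty\lesssim h^{-d/2p}\sup_y\|g\|_{L^p(B(y,1))}.$$
Put $s=-1-h$ and $Y=\sup_{s<\tau\le-1}(\tau-s)^{d/2p}\|u(\tau)\|_\infty$, which is finite. The integral equation gives
$$Y\le CM+CMh^{\gamma_p}Y+h^{1+d/2p}\|f\|_\infty .$$
It remains to choose $h$ with $CMh^{\gamma_p}\le1/2$. \ep

\begin{lem}\label{compact}{\rm(Compactness)}
Let $r_n\to\infty$ and let $u_n$ be solutions on $(-r_n,0)$ with forces $f_n$, where $\|f_n\|_\infty\to0$. Suppose that
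$$\sup_{-r_n<t<0}\ \sup_y\ (-t)^{\gamma_p}\|u_n(t)\|_{L^p(B(y,r_n))}\le M+o(1).$$
Then a subsequence converges locally uniformly to an unforced ancient solution $U$ with $[U]_p\le M$ and $[U]_\infty\le C(M)$.
\end{lem}
\pf By Lemma \ref{smooth}, $u_n$ is uniformly bounded on $\R^d\times J$ for each compact $J\subset(-\infty,0)$ and large $n$. The integral equation and \eqref{kernel} then give equicontinuity. We extract a locally uniformly convergent subsequence and pass to the limit in the integral equation by dominated convergence. The bounds pass to the limit as well. \ep

\begin{lem}\label{lower}{\rm(Backward lower bound)}
If $U\not\equiv0$ is ancient, then $(-t)^{\gamma_p}\|U(t)\|_p>c_p$ for all sufficiently negative $t$.
\end{lem}
\pf Suppose this fails along $t_n\to-\infty$. By \eqref{small}, $\|U(t)\|_p\le2c_p(-t_n)^{-\gamma_p}$ on $[t_n,0)$, so $U\equiv0$. \ep

\begin{lem}\label{zoom}{\rm(Blowup limit)}
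Let $u$ be a solution, possibly forced, which blows up at $T<\infty$. Suppose that for some $r>0$,
$$\limsup_{t\to T}\,(T-t)^{\gamma_p}\sup_y\|u(t)\|_{L^p(B(y,r))}\le M<\infty.$$
Then there is an unforced ancient solution $U\not\equiv0$ with $[U]_p\le M$.
\end{lem}
\pf Let $T=0$. By the forced version of \eqref{small}, there are $\lambda_n\to0$ and $x_n$ with $\lambda_n|u(x_n,-\lambda_n^2)|\ge c_\infty/2$. Apply Lemma \ref{compact} to $u_n=\lambda_nu(x_n+\lambda_nx,\lambda_n^2t)$ with $r_n=\lambda_n^{-1/2}$. The forces are $O(\lambda_n^3)$, and the limit satisfies $|U(0,-1)|\ge c_\infty/2$. \ep

\subsection{Existence of minimal solutions}

\begin{prop}\label{min}
We have $M_p=\inf\{[U]_p:\ U\not\equiv0\text{ ancient}\}$. If $M_p<\infty$, then some ancient solution $U$ blows up at time $0$ and satisfies $[U]_p=\ell_p(U)=M_p$.
\end{prop}
\pf Denote the infimum by $m$. Lemma \ref{zoom} gives $m\le M_p$, so we may assume $m<\infty$. Choose ancient solutions $U_n\not\equiv0$ with $[U_n]_p\to m$. By Lemma \ref{smooth}, $[U_n]_\infty\le A$ for some $A$.

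{\it Claim.} There is $R=R(A)$ such that, for any ancient $U$ with $[U]_\infty\le A$,
$$\sqrt{-t}\,|U(x,t)|\ge c_\infty\ \Longrightarrow\ \max_{|x'-x|\le R\sqrt{-t}}\sqrt{-9t}\,|U(x',9t)|\ge c_\infty .$$
Indeed, we may normalize $(x,t)=(0,-1)$. If no such $R$ exists, Lemma \ref{compact} produces an ancient solution with $|U(0,-1)|\ge c_\infty$ and $3\|U(-9)\|_\infty\le c_\infty$. This contradicts \eqref{small}.

By Lemma \ref{lower}, after a spatial translation and a scaling we have $|U_n(0,-1)|\ge c_\infty$. Iterating the Claim gives
$$\max_{|x|\le R3^k}3^k|U_n(x,-9^k)|\ge c_\infty,\qquad k\ge0.$$
Let $U$ be a subsequential limit of $S_{3^n}U_n$. Then $[U]_p\le m$, and taking $k=n-j$ we find
$$\max_{|x|\le R3^{-j}}|U(x,-9^{-j})|\ge c_\infty3^j,\qquad j\ge0.$$
Thus $NS(U(-1))(t)=U(t-1)$ blows up at time $1$, and $M_p\le\ell_p(U)\le[U]_p\le m$. \ep

\subsection{The case $p=\infty$}

\noindent{\bf Proof of Theorem \ref{end}.} The last assertion is contained in Proposition \ref{min}. To prove \eqref{morrey}, we may take $r=1$ by scaling, and then only $t>-1$ needs an argument. Fix $\phi\in C_c^\infty(B(0,2))$ with $0\le\phi\le1$ and $\phi=1$ on $B(0,1)$. Put
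$$\mathcal E(t)=\sup_y\int|U(x,t)|^2\phi(x-y)\,dx .$$
This function is locally bounded for $t<0$, and $\mathcal E(-1)\lesssim[U]_\infty^2$.

The pressure of a bounded mild solution is $R_iR_j(U_iU_j)$, where $R_i$ are the Riesz transforms \cite{GIM}. On $B(y,2)$ it equals $\pi_1+\pi_2$ up to a function of time, where
$$\pi_1=R_iR_j(1_{B(y,4)}U_iU_j),\qquad|\pi_2|\lesssim\int_{|z-y|>4}\frac{|U(z,t)|^2}{|z-y|^{d+1}}\,dz .$$
Both terms are $O(\|U(t)\|_\infty\mathcal E(t)^{1/2})$ in $L^2(B(y,2))$. The local energy identity therefore gives
$$\mathcal E(t)\le\mathcal E(-1)+C\int_{-1}^t\big(1+[U]_\infty(-s)^{-1/2}\big)\mathcal E(s)\,ds .$$
The coefficient is integrable on $(-1,0)$, so Gronwall's inequality proves \eqref{morrey}. Finally,
$\|\triangle_jU(t)\|_\infty\lesssim2^{jd/2}\sup_y\|U(t)\|_{L^2(B(y,2^{-j}))}\lesssim2^j$. \ep

\section{Critical norms of type-I solutions}\label{s3}

\noindent{\bf Proof of Theorem \ref{crit}.} Shift time so that the solution lives on $(a,0)$. Then $\|u(t)\|_p\lesssim(-t)^{-\gamma_p}$ and
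$$u=h-\A_a(u\otimes u).$$
Here $a=-\infty$ and $h=0$ in the ancient case, because $\|u(s)\|_p\to0$ as $s\to-\infty$. In the other case $a$ is finite and $h=e^{(t-a)\Delta}u_0$. This field is bounded in $\B_1$, and in $L^q$ for $d<q\le p$.

{\it Step 1.} Suppose that $\|u(t)\|_r\lesssim(-t)^{-\gamma_r}$ for some $r\in(d,p]$, and let $\max(d,r/2)<q\le r$. By \eqref{LrLq} and \eqref{beta},
$$\|\A_a(u\otimes u)(t)\|_q\lesssim\int_{-\infty}^t(t-s)^{-\frac12-\frac dr+\frac d{2q}}(-s)^{-1+\frac dr}ds\lesssim(-t)^{-\gamma_q}.$$
By iteration, $\|u(t)\|_q\lesssim(-t)^{-\gamma_q}$ for all $d<q\le p$. For $q>p$, Lemma \ref{smooth} and interpolation give $\ell_q(u)<\infty$.

{\it Step 2.} Suppose that for some $q\ge1$ and $0\le\beta<1$,
\begin{equation}\label{source}
\|\triangle_j(u\otimes u)(s)\|_q\lesssim2^{j(2-d/q-2\beta)}(-s)^{-\beta}.
\end{equation}
Then $u$ is bounded in $\B_q$. This follows from \eqref{dyadic} and
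$$\int_{-\infty}^te^{-c4^j(t-s)}(-s)^{-\beta}ds\le\int_0^\infty e^{-c4^j\tau}\tau^{-\beta}d\tau\lesssim4^{j(\beta-1)}.$$
For $d/2<q\le p/2$, Step 1 gives \eqref{source} with $\beta=2\gamma_{2q}$. So $u$ is bounded in $\B_b$ for some $b<d$.

{\it Step 3.} Suppose that $u$ is bounded in $\B_b$ with $p'\le b<d$, where $p'=p/(p-1)$. Let $1/q=1/b+1/p$. Since $\triangle_j$ annihilates $P_{\le2^{j-4}}u\otimes P_{\le2^{j-4}}u$, we have
$$\|\triangle_j(u\otimes u)(s)\|_q\lesssim\|u\|_p\|u-P_{\le2^{j-4}}u\|_b\lesssim(-s)^{-\gamma_p}2^{j(1-d/b)}.$$
This is \eqref{source} with $\beta=\gamma_p$, so $u$ is bounded in $\B_q$. After finitely many repetitions $u$ is bounded in $\B_{p'}$, and one more gives $\B_1$. The embeddings of $\B_1$ complete the proof. \ep

\section{Blowup profile of minimal solutions}\label{s4}

Let $d<p<\infty$ and $\rho(x,t)=|x|+\sqrt{-t}$. The first lemma shows that a minimal solution cannot concentrate at two well-separated places.

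\begin{lem}\label{one}{\rm(One bubble)}
Let $u$ be a solution on $[-1,0)$ which blows up at time $0$, with $\ell_p(u)=M_p<\infty$. There is $x_0\in\R^d$ with the following property. For each $\e>0$ there are $R>0$ and $t_\e<0$ such that
\begin{equation}\label{tight}
\sqrt{-t}\,|u(x,t)|\le\e\qquad\text{if }\ t\ge t_\e,\ \ |x-x_0|\ge R\sqrt{-t}.
\end{equation}
\end{lem}
\pf Call $(x,t)$ \emph{$\e$-active} if $\sqrt{-t}\,|u(x,t)|\ge\e$. We claim that there are $R_\e$ and $t_\e$ such that any two $\e$-active points satisfy
\begin{equation}\label{near}
t_\e\le t\le t'\le t/4\ \Longrightarrow\ |x-x'|\le R_\e\sqrt{-t}.
\end{equation}
Otherwise there are such pairs with $\lambda_n:=\sqrt{-t_n}\to0$ and $|x_n-x_n'|/\lambda_n\to\infty$. By Lemma \ref{compact}, the fields
$$\lambda_nu(x_n+\lambda_nx,\lambda_n^2t)\qquad\text{and}\qquad\lambda_nu(x_n'+\lambda_nx,\lambda_n^2t)$$
converge along a subsequence to ancient solutions $U$ and $U'$. Both are nonzero, since the points are active. The two centers move apart, so integration over two disjoint large balls gives
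$$\|U(t)\|_p^p+\|U'(t)\|_p^p\le M_p^p(-t)^{-p\gamma_p},\qquad t<0.$$
By Lemma \ref{lower}, there is $\tau>0$ such that $(-t)^{\gamma_p}\|U'(t)\|_p>c_p$ for $t\le-\tau$. Hence $\widetilde U(t)=U(t-\tau)$ satisfies $[\widetilde U]_p^p\le M_p^p-c_p^p$. It is nonzero, again by Lemma \ref{lower}. This contradicts Proposition \ref{min} and proves \eqref{near}.

By \eqref{small}, there is a $c_\infty$-active point $(x(t),t)$ at each time. Summing \eqref{near} over the times $4^{-k}t$, we see that $x(t)$ tends to a limit $x_0$, and that $|x(t)-x_0|\lesssim\sqrt{-t}$ for $t$ near $0$. For $\e\le c_\infty$, we obtain \eqref{tight} by applying \eqref{near} with $(x',t')=(x(t),t)$. \ep

\begin{lem}\label{point}{\rm(Pointwise bound)}
Let $u$ be a solution on $[-1,0)$ with $\sup_t\sqrt{-t}\,\|u(t)\|_\infty<\infty$. Suppose that $u$ has the property \eqref{tight} with $x_0=0$, and that $u(-1)$ tends to zero at infinity. Let $\beta\in\{0,1\}$. If $|u(x,-1)|\lesssim\beta+(1+|x|)^{-1}$, then $|u|\lesssim\beta+\rho^{-1}$.
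\end{lem}
\pf Put $W_a=(-t)^{(a-1)/2}\rho^{-a}$. Then $W_a$ decreases in $a$, $W_1=\rho^{-1}$ and $W_{3/4}^2=W_0W_{3/2}$. Define
$$\K g(x,t)=\int_{-1}^t\int_{\R^d}(|x-y|+\sqrt{t-s})^{-d-1}g(y,s)\,dy\,ds .$$
Integration in $y$ and \eqref{beta} give
\begin{equation}\label{K1}
\K(W_0^2)\lesssim W_0,\qquad\K\big(W_0(-t)^{-1/8}\big)\lesssim(-t)^{-1/8},\qquad\K\big((-t)^{-1/4}\big)\lesssim1.
\end{equation}
We also have
\begin{equation}\label{K2}
\K(W_0W_{3/4})\lesssim W_{3/4},\qquad\K(W_0W_{3/2})\lesssim W_1 .
\end{equation}
To see this, extend the time integral to $-\infty$ and scale so that $\rho(x,t)=1$. Let $a\in\{3/4,3/2\}$, and note that $W_0W_a=(-s)^{a/2-1}\rho^{-a}$. Where $\rho(y,s)\le1/2$, we have $|x-y|\ge1-\sqrt{-s}-|y|\ge1/2$. This region contributes $O(1)$, because $(-s)^{a/2-1}|y|^{-a}$ is locally integrable. In the remaining region $\rho(y,s)\gtrsim(1-s)^{1/2}$, so its contribution is at most a constant times
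$$\int_{-\infty}^t(t-s)^{-1/2}(-s)^{a/2-1}(1-s)^{-a/2}ds .$$
For $a=3/4$ this is $O((-t)^{-1/8})$ by \eqref{beta}. For $a=3/2$ it is at most $\int_0^\infty\tau^{-3/4}(1+\tau)^{-3/4}d\tau<\infty$. This proves \eqref{K2}.

Fix a small $\e$. The flow preserves the space of continuous fields vanishing at infinity and is continuous in it. So, after enlarging $R$, \eqref{tight} holds for all $t\in[-1,0)$. Hence
$$|u|^2\le\e W_0|u|+C_RW_0W_{3/2}.$$
From \eqref{NSI} and \eqref{kernel} we have
\begin{equation}\label{duh}
|u|\le C(\beta+W_1)+C_0\K(|u|^2),\qquad C_0=C_0(d).
\end{equation}
With $Z=W_{3/4}+\beta(-t)^{-1/8}$, it follows that
$$|u|\le CZ+C_0\e\,\K(W_0|u|).$$
By \eqref{K1} and \eqref{K2}, if $\e=\e(d)$ is small, the positive operator $C_0\e\,\K(W_0\,\cdot)$ maps $Z$ below $Z/2$ and $W_0$ below $W_0/2$. We iterate, starting from $|u|\le CW_0$, and obtain $|u|\le2CZ+2^{-n}CW_0$ for every $n$. Thus $|u|\lesssim Z$, and so
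$$|u|^2\lesssim W_0W_{3/2}+\beta(-t)^{-1/4}.$$
Inserting this in \eqref{duh} gives the result. \ep

\section{Perturbation of ancient solutions}\label{s5}

In this section we prove Theorem \ref{local}. We write $\gamma=\gamma_p$ and $\A=\A_{-1}$.

Let $\Omega$ be the set of limit points of $S_{2^n}U$ as $n\to+\infty$, for locally uniform convergence. By Lemma \ref{compact}, $\Omega$ is a nonempty compact metrizable space. The map $\Theta=S_{1/2}$ is a homeomorphism of $\Omega$. All $V\in\Omega$ satisfy \eqref{decay} with the same constant, so $[V]_p\le C$. For the same reason, convergence is uniform on $\R^d\times J$ for each compact $J\subset(-\infty,0)$. Lemma \ref{lower} now gives $\sqrt{-t}\,\|V(t)\|_\infty\ge c_\infty$ for all $t<0$. Thus every $V\in\Omega$ blows up at time $0$, and by \eqref{small},
\begin{equation}\label{Vlow}
(-t)^\gamma\|V(t)\|_p>c_p .
\end{equation}

For $\alpha\ge0$, let $\X_\alpha\subset C([-1,0);L^p)$ and $\Y_\alpha\subset C([-1,0);L^{p/2})$ be the Banach spaces with norms
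$$\|w\|_{\X_\alpha}=\sup_t(-t)^{\gamma-\alpha}\|w(t)\|_p,\qquad\|F\|_{\Y_\alpha}=\sup_t(-t)^{2\gamma-\alpha}\|F(t)\|_{p/2}.$$
These norms increase with $\alpha$, and
\begin{equation}\label{prod}
\|v\otimes w\|_{\Y_{\alpha+\alpha'}}\le\|v\|_{\X_\alpha}\|w\|_{\X_{\alpha'}} .
\end{equation}

\subsection{The linearized equation}

We solve the linearized equation with a loss in the rate of decay, from $2\delta$ to $\delta$. The quadratic nonlinearity recovers this loss.

\begin{prop}\label{lin}
There are $V\in\Omega$, $\delta\in(0,\gamma/2)$, a finite-dimensional space $E\subset C_c^\infty\cap L^p_\sigma$, and a bounded linear map
$\mathscr S:L^p_\sigma\times\Y_{2\delta}\to\X_\delta\times E$ such that $(w,\zeta)=\mathscr S(g,F)$ satisfies
\begin{equation}\label{lineq}
w=e^{(t+1)\Delta}(g+\zeta)-\A(V\otimes w+w\otimes V+F),\qquad-1\le t<0.
\end{equation}
\end{prop}
\pf {\it Step 1. The evolution over one scale.} Let $J=[-1,-1/4]$ and $Y=C(J;L^p_\sigma)$. For $V\in\Omega$, put $\mathcal L_Vw=\A(V\otimes w+w\otimes V)$. By \eqref{LrLq},
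\begin{equation}\label{volt}
\|\mathcal L_Vw(t)\|_p\lesssim\int_{-1}^t(t-s)^{-1/2}\|V(s)\|_\infty\|w(s)\|_p\,ds .
\end{equation}
Hence the Volterra operator $I+\mathcal L_V$ is invertible on $Y$. Its inverse is uniformly bounded and depends continuously on $V$ in the operator norm. Define $G:L^p_\sigma\to Y$ and $D:Y\to L^p_\sigma$ by
$$Gh=e^{(t+1)\Delta}h,\qquad Dw=\tfrac12w(\cdot/2,-1/4),$$
and let
$$A_V:=D(I+\mathcal L_V)^{-1}G=DG-D(I+\mathcal L_V)^{-1}\mathcal L_VG .$$
We have $\|DG\|\le2^{-1+d/p}=4^{-\gamma}$.

The operator $\mathcal L_VG$ is compact. Indeed, replace $V$ by its restriction to $B(0,1/\eta)\times[-1+\eta,-1/4]$, extended by zero. By \eqref{decay} and \eqref{volt}, this changes $\mathcal L_V$ by $O(\sqrt\eta)$ in norm. On this cylinder the functions $Gh$, $\|h\|_p\le1$, are bounded in $C^1$, so the truncated operator is compact by the Arzel\`a-Ascoli theorem. Thus $A_V$ is the sum of a compact operator and an operator of norm at most $4^{-\gamma}$.

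{\it Step 2. The choice of $V$.} By the Krylov-Bogolyubov theorem, $\Theta$ has an ergodic invariant Borel probability measure $\mu$ on $\Omega$. We apply Theorem \ref{MET} with $\theta=4^{-\delta}$ for an admissible $\delta\in(0,\gamma/2)$. Fix $V\in\Omega$ for which its conclusion holds, and use the notation of that theorem. Since $\theta<1$, we have $C_k\lesssim\theta^{-k}$.

Divergence-free $C_c^\infty$ fields are dense in $L^p_\sigma$, and $\Pi_0$ has finite rank. So there is a finite-dimensional space $E$ of such fields which $\Pi_0$ maps bijectively onto its range.

{\it Step 3. The solution.} On $J$, put
$$V_k=\Theta^kV,\qquad w_k=S_{2^{-k}}w,\qquad F_k=4^{-k}F(2^{-k}x,4^{-k}t),\qquad h_k=w_k(-1).$$
By scaling, \eqref{lineq} is equivalent to
\begin{equation}\label{steps}
w_k=(I+\mathcal L_{V_k})^{-1}(Gh_k-\A F_k),\qquad h_{k+1}=Dw_k,\qquad h_0=g+\zeta .
\end{equation}
Since $p>d$, \eqref{LrLq} gives
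$$\|\A F_k\|_Y\lesssim\sup_J\|F_k\|_{p/2}\lesssim\theta^{2k}\|F\|_{\Y_{2\delta}} .$$
We therefore have to solve
$$h_{k+1}=A_kh_k+\xi_k,\qquad\xi_k=-D(I+\mathcal L_{V_k})^{-1}\A F_k,$$
where $\|\xi_k\|_p\lesssim\theta^{2k}\|F\|_{\Y_{2\delta}}$. Set
$$b_n=\sum_{0\le k<n}A(n,k+1)(I-\Pi_{k+1})\xi_k-\sum_{k\ge n}A(n,k+1)\Pi_{k+1}\xi_k .$$
By \eqref{dich}, the $k$-th term is at most a constant times
$$\theta^{-k}\,\theta^{n-k}e^{-a|n-k|}\,\theta^{2k}\|F\|_{\Y_{2\delta}}=\theta^ne^{-a|n-k|}\|F\|_{\Y_{2\delta}} .$$
Hence $\|b_n\|_p\lesssim\theta^n\|F\|_{\Y_{2\delta}}$. Also $b_{n+1}=A_nb_n+\xi_n$.

Let $\zeta$ be the unique element of $E$ with $\Pi_0(g+\zeta-b_0)=0$, and put
$$h_n=b_n+A(n,0)(g+\zeta-b_0).$$
This sequence solves the recursion with $h_0=g+\zeta$. By \eqref{dich} and \eqref{steps},
$$\|\zeta\|_p+\sup_n\theta^{-n}\big(\|h_n\|_p+\|w_n\|_Y\big)\lesssim\|g\|_p+\|F\|_{\Y_{2\delta}} .$$
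Scaling back, we obtain the required bound for $w$ in $\X_\delta$. The construction is linear in $(g,F)$. \ep

\subsection{The whole space}

\noindent{\bf Proof of Theorem \ref{local}(i).} Take $V,\delta,E$ from Proposition \ref{lin}, and let $g=\varphi-V(-1)$. By \eqref{prod}, if $\|g\|_p$ is small, the map $(w,\zeta)\mapsto\mathscr S(g,w\otimes w)$ is a contraction on a ball of radius $C\|g\|_p$ in $\X_\delta\times E$. For its fixed point, $V+w\in C([-1,0);L^p)$ solves \eqref{NSI} with value $\varphi+\zeta$ at time $-1$. By uniqueness,
$$NS(\varphi+\zeta)(t)=(V+w)(t-1),\qquad0\le t<1.$$
The bound on $w$ is the stated estimate. Together with \eqref{Vlow}, it shows that $T(\varphi+\zeta)=1$. \ep

\subsection{The periodic case}

\noindent{\bf Proof of Theorem \ref{local}(ii).} Again let $g=\varphi-V(-1)$. Let $Q'=\frac12Q$ and
$$\Sigma v=1_Q\sum_{n\in\mathbb Z^d\setminus\{0\}}v(\cdot+Ln).$$
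For $(w,\zeta,z)\in\X_\delta\times E\times\X_{2\delta}$, put $v=V+w$, $\tilde u=1_Q(v+z)$ and
\begin{align*}
F&=\tilde u\otimes\tilde u-V\otimes V-V\otimes w-w\otimes V\\
&=1_Q(w\otimes w+v\otimes z+z\otimes v+z\otimes z)-1_{Q^c}(V\otimes V+V\otimes w+w\otimes V),\\
z'&=\Sigma\big(e^{(t+1)\Delta}(\varphi+\zeta)-\A(\tilde u\otimes\tilde u)\big).
\end{align*}
We look for a fixed point of $\mathscr T(w,\zeta,z)=(\mathscr S(g,F),z')$ in the ball
$$\|w\|_{\X_\delta}+\|\zeta\|_p+\Lambda\|z\|_{\X_{2\delta}}\le r,\qquad r\le1\le\Lambda .$$
Lipschitz constants below refer to the norm on the left. Constants $C$ are independent of $\varphi,L,r,\Lambda$, and $\eta_L$ denotes quantities that tend to $0$ as $L\to\infty$ for fixed $\varphi$.

By \eqref{decay} and $2\delta<\gamma$,
$$\|V\|_{\X_0}\le C,\qquad\|1_{(Q')^c}V\|_{\X_{2\delta}}\le CL^{-2\gamma}.$$
So \eqref{prod} gives $\|F\|_{\Y_{2\delta}}\le C(r^2+r/\Lambda)+\eta_L$. The map $(w,\zeta,z)\mapsto F$ has Lipschitz constant at most $C(r+1/\Lambda)+\eta_L$.

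Next we estimate $z'$. Since $\varphi$ and all elements of $E$ are supported in a fixed ball, the heat term has norm and Lipschitz constant at most $\eta_L$. For the other term we use
\begin{equation}\label{sig}
\|\Sigma\A(1_{Q'}H)\|_{\X_{2\delta}}\le CL^{-1}\|H\|_{\Y_0},\qquad
\|\Sigma\A(1_QH)\|_{\X_{2\delta}}\le C\|H\|_{\Y_{2\delta}} .
\end{equation}
To prove the first bound, note that $|x+Ln-y|\gtrsim L|n|$ for $x\in Q$, $y\in Q'$ and $n\ne0$. By \eqref{kernel} and H\"older's inequality,
$$\|\Sigma\A(1_{Q'}H)(t)\|_p\le CL^{d/p}L^{-d-1}L^{d(1-2/p)}\int_{-1}^0\|H(s)\|_{p/2}\,ds ,$$
and $(-s)^{-2\gamma}$ is integrable. In the second bound, the terms with $\max_i|n_i|\ge2$ are treated in the same way. Each of the other $3^d-1$ terms is bounded, by \eqref{LrLq} and \eqref{beta}, by
$$C\int_{-\infty}^t(t-s)^{-1+\gamma}(-s)^{-2\gamma+2\delta}ds\ \|H\|_{\Y_{2\delta}}=C(-t)^{-\gamma+2\delta}\|H\|_{\Y_{2\delta}} .$$

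We have $\|\tilde u\|_{\X_0}\le C$ and $\|1_{Q\setminus Q'}\tilde u\|_{\X_\delta}\le r+\eta_L$. Split $\tilde u\otimes\tilde u$ into its parts on $Q'$ and on $Q\setminus Q'$, and apply \eqref{sig}. This gives $\|z'\|_{\X_{2\delta}}\le Cr^2+\eta_L$, with Lipschitz constant at most $Cr+\eta_L$.

Altogether, $\mathscr T$ takes values of norm at most $C(\|g\|_p+\Lambda r^2+r/\Lambda+\Lambda\eta_L)$, and its Lipschitz constant is at most $C(\Lambda r+1/\Lambda+\Lambda\eta_L)$. Choose in turn $\Lambda$ large, $r$ small, $\|g\|_p$ small and $L$ large. Then $\mathscr T$ is a contraction of the ball.

At the fixed point, \eqref{lineq} and the equation for $V$ give
$$v=e^{(t+1)\Delta}(\varphi+\zeta)-\A(\tilde u\otimes\tilde u),\qquad z=\Sigma v .$$
In particular $v(t)\in L^1$, and $u=\sum_nv(\cdot+Ln)$ is the periodic extension of $\tilde u$. Summing the translates of the last equation for $v$, we see that $u$ solves \eqref{NSI} with the required periodic datum at time $-1$. It is continuous in time with values in $L^p(Q)$, so by uniqueness it is the smooth periodic solution. On $Q$ we have $u-V=w+z$, which is bounded in $\X_\delta$. Since $\|V(t)\|_{L^p(Q^c)}$ is bounded, \eqref{Vlow} shows that $u$ blows up at time $0$. A shift of time completes the proof. \ep

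\section{Proof of Theorem \ref{main}}\label{s6}

We begin with (iv). After a time shift and a scaling, $[T/2,T)$ becomes $[-1,0)$. The field $u(-1)$ lies in $L^p$ and has bounded gradient, so it tends to zero at infinity. By Lemma \ref{smooth}, $\sqrt{-t}\,\|u(t)\|_\infty$ is bounded. Lemma \ref{one} and Lemma \ref{point} with $\beta=1$ give the pointwise bound. Since $u$ blows up, $x_0$ is a singular point, and it is the only one.

Next let $U_0$ be the minimal ancient solution of Proposition \ref{min}. By (iv), after a translation $|U_0|\lesssim1+\rho^{-1}$ for $t$ near $0$. Let $U$ be a subsequential limit of $S_\lambda U_0$ as $\lambda\to0$. Then $[U]_p\le M_p$ and $U$ satisfies \eqref{decay}. For small $\lambda$ we have
$$\|S_\lambda U_0(-1)\|_\infty>c_\infty,\qquad|S_\lambda U_0(x,-1)|\lesssim\lambda+|x|^{-1},$$
where the first inequality comes from \eqref{small}. Hence $U\not\equiv0$.

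Apply Theorem \ref{local} to $U$. The resulting solution $V$ satisfies \eqref{decay} and $[V]_p\le M_p$, and it blows up at time $0$. By the definition of $M_p$, $\ell_p(V)=[V]_p=M_p$. Theorem \ref{crit} gives the Besov bounds. This proves (ii).

For (i), choose a divergence-free $\varphi\in C_c^\infty$ close to $V(-1)$ in $L^p$. Let $\Phi_0=\varphi+\zeta\in C_c^\infty$, with $\zeta$ from Theorem \ref{local}(i). Then $T(\Phi_0)=1$, $\ell_p(\Phi)=\ell_p(V)=M_p$, and
$$\sup_t(1-t)^{\gamma_p}\|\Phi(t)\|_p\le M_p+C\|\varphi-V(-1)\|_p .$$
Lemmas \ref{smooth}, \ref{one} and \ref{point}, now with $\beta=0$, give the first bound in \eqref{bounds} after a translation. Theorem \ref{crit} gives the second.

For (iii), the solution of Theorem \ref{local}(ii) satisfies
$$\limsup_{t\to1}\,(1-t)^{\gamma_p}\|u(t)\|_{L^p(Q)}=\ell_p(V)=M_p,$$
and a scaling makes its period equal to $1$. By Lemma \ref{zoom} and Proposition \ref{min}, no periodic blowup solution has a smaller value. \ep

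\noindent{\bf Proof of Corollary \ref{equiv}.} Theorem \ref{main} shows that (a) implies (d) and (e). Integrating the pointwise bound, we see that (d) implies (b), and also (f) with $f=0$. Clearly (b) implies (a). By Lemma \ref{zoom}, each of (e) and (f) implies (c). Finally, (c) implies (a) by Proposition \ref{min}. \ep

\appendix
\section{The multiplicative ergodic theorem}

We use the theorem of Gonz\'alez-Tokman and Quas \cite[Theorem A]{GTQ}, together with the tempered estimates of Backes and Dragi\v cevi\'c \cite[Proposition 3.2]{BD}; see also \cite[Proposition 1]{DZZ}. They take the following form in our setting.

\begin{thm}\label{MET}
Let $\Theta$ be a homeomorphism of a compact metric space $\Omega$, with an ergodic invariant Borel probability measure $\mu$. Let $\omega\mapsto A_\omega$ be a norm-continuous family of bounded operators on a separable Banach space $X$. Assume that each $A_\omega$ is the sum of a compact operator and an operator of norm at most $\theta_0$. Then the following holds for every $\theta>\theta_0$ outside a countable set, and for $\mu$-almost every $\omega$.

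Write $A_k=A_{\Theta^k\omega}$, and $A(n,k)=A_{n-1}\cdots A_k$ for $n\ge k\ge0$. There are projections $\Pi_k$ of finite rank such that $A_k\Pi_k=\Pi_{k+1}A_k$ and $A_k$ maps $\Pi_kX$ bijectively onto $\Pi_{k+1}X$. There are also $a>0$ and numbers $C_k\ge1$ with $k^{-1}\log C_k\to0$ such that
\begin{equation}\label{dich}
\begin{aligned}
\|A(n,k)(I-\Pi_k)\|&\le C_k\,\theta^{n-k}e^{-a(n-k)},&&n\ge k,\\
\|A(n,k)\Pi_k\|&\le C_k\,\theta^{n-k}e^{-a(k-n)},&&n\le k .
\end{aligned}
\end{equation}
For $n<k$, the operator $A(n,k)$ is the inverse of $A(k,n):\Pi_nX\to\Pi_kX$.
\end{thm}

To compare this with the references, note that $A(n,0)$ has index of compactness at most $\theta_0^n$. The Lyapunov exponents above $\log\theta_0$ are therefore isolated and have finite multiplicity. If $\log\theta$ is not one of them, the cocycle $\theta^{-1}A$ has no zero exponent, and \eqref{dich} is its tempered exponential dichotomy. The references assume that the top exponent exceeds the exponential growth rate of the index of compactness. If it does not, we apply them to $A_\omega\oplus2\theta$ on $X\oplus\R$, and obtain the statement with $\Pi_k=0$.

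\end{document}
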